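# Generic loss of smoothness for the three-dimensional Euler equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the three-dimensional form of Yudovich's conjecture on generic loss of smoothness in $W^{2,p}$, $3<p<\infty$, and in the little Hölder spaces $c^{1,\alpha}$, $0<\alpha<1$. On the torus, the whole space and every smooth bounded domain, a generic solution either blows up in finite time or loses smoothness in every open set of fluid particles. The proof applies Shnirelman's microlocal Lyapunov function to waves that are constant along vortex lines, at a scale where the flow map is almost affine.

## 1. Introduction

Let $d\in\{2,3\}$, and let $\Omega$ be $\mathbb T^d$, $\mathbb R^d$ or a smooth bounded domain in $\mathbb R^d$. We consider
$$\partial_tu+u\cdot\nabla u+\nabla P=0,\qquad \operatorname{div}u=0,\qquad u\text{ tangent to }\partial\Omega .$$
Write $\omega=\operatorname{curl}u$ for the vorticity, $\Phi_t$ for the flow map and $T_*\in(0,\infty]$ for the lifespan.

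Yudovich conjectured that the vorticity gradient grows without bound for a substantial set of ideal flows, dense enough to contain arbitrarily small disturbances of every steady flow [19, 15]. Drivas and Elgindi [6] propose in particular that no steady solution is stable in $C^{1,\alpha}$, and that growth is generic.

### Previous results

In two dimensions, Koch [13] showed that an unbounded $D\Phi_t$ implies instability. Generic growth near certain stable steady states was proved in [6, 7]. Shnirelman [17] constructed a microlocal Lyapunov function. Said [16] made it quantitative and deduced growth of a high, data-dependent norm of $\Phi_t$.

The best result is that of Alazard and Said [1], who settled the conjecture on $\mathbb T^2$ and $\mathbb R^2$. For generic vorticity in $W^{1,p}(\mathbb T^2)$, $p>2$, they prove $\sup_t\|\nabla\omega(t)\|_{L^p}=\infty$. They also treat $C^1$ and all $H^s$, $s>1$, and indicate an extension to bounded planar domains. On the torus their proof uses a monotonicity formula for the rotation angle of $D\Phi_t$, which is specific to two dimensions.

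In three dimensions, particular solutions are known to blow up. See Elgindi [8] for $C^{1,\alpha}$ data, and OpenAI's construction, presented in [20], and Alpöge, Buckmaster and Coiculescu [2] for smooth data. These results concern specially constructed data. I know of no previous genericity theorem on $\mathbb T^3$ or on a general bounded domain in $\mathbb R^3$.

### New results

We treat two cases together.

* **(S)** $d<p<\infty$, $\mathcal Y=W^{1,p}$ and $[g]_O=\|\nabla g\|_{L^p(O)}$. Put $\alpha=1-d/p$ and $s=2$.
* **(H)** $0<\alpha<1$, $\mathcal Y=C^\alpha$, and $[g]_O$ is the $\alpha$-Hölder seminorm on $O$. Put $s=1+\alpha$.

Let $\mathcal X$ be the completion of the divergence-free tangent fields in $\bigcap_kH^k(\Omega)$ for the norm $\|u\|_{\mathcal X}=\|u\|_{L^2}+\|Du\|_{\mathcal Y}$. This is the usual phase space of $W^{2,p}$, respectively little Hölder $c^{1,\alpha}$, velocities.

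**Theorem 1.** *In both cases the following hold.*

*(a) The set of $u_0\in\mathcal X$ with $\sup_{0\le t<T_*}[\omega(t)]_\Omega=\infty$ is a dense $G_\delta$.*

*(b) For every $u_0$ in a dense $G_\delta$ subset of $\mathcal X$, either $T_*<\infty$, or*
$$\limsup_{t\to\infty}\,[\omega(t)]_{\Phi_t(O)}=\infty\qquad\text{for every nonempty open }O\subset\Omega .$$

In particular, no steady state in $\mathcal X$ is Lyapunov stable in $\mathcal X$. No symmetry or geometric assumption is made. For $d=3$, part (a) in case (S) is the counterpart of the main theorem of [1]. Part (b) goes beyond [1] also for $d=2$, where $T_*=\infty$: the growth occurs in every piece of the fluid.

The theorem does not decide which alternative in (b) is typical. It also makes no claim in topologies controlling more than two derivatives of $u$.

### Method

If the theorem fails, a bound holds uniformly on a dense subset of a ball. An argument in the spirit of Koch then bounds $D\Phi_t$ (Section 3). This use of Baire's theorem follows [10, 6, 1]. The main task is to contradict the two bounds together.

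The key idea of [17, 16] is to multiply the high-frequency part of $\Phi_t$ by the low-frequency part of $(D\Phi_t)^{-1}$, and to pair the result with the high frequencies of the initial vorticity. In two dimensions this pairing is monotone to leading order. We add three ingredients.

1. In three dimensions, vortex stretching turns most short waves into oscillations. We therefore use waves whose phase is constant along vortex lines.
2. We insert such waves at $n$ dyadic scales. By Plancherel's theorem, a Lipschitz flow map is $O(n^{-1/2})$-close to affine, on average, at most of these scales. At such a scale Shnirelman's linearisation is valid over arbitrarily long times, with no bound on higher derivatives of $\Phi_t$.
3. In case (S), one stretching term is still as large as the main term. We remove it by homogenisation in time.

## 2. Standard facts

We use the following classical results; see [3, 11] for Sobolev spaces and [4, 13] for Hölder spaces. Divergence-free tangent fields satisfy the elliptic estimate
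$$\|u\|_{\mathcal X}\le C\big(\|u\|_{L^2}+[\operatorname{curl}u]_\Omega\big).\tag{2.1}$$
Each $u_0\in\mathcal X$ generates a unique maximal solution, continuous in $L^2\cap C^1$. It conserves energy and satisfies
$$\|u(t)\|_{\mathcal X}\le C\|u_0\|_{\mathcal X}\exp\Big(C\int_0^t\|Du\|_{L^\infty}\Big).\tag{2.2}$$
If $T_*<\infty$, then $\|u(t)\|_{\mathcal X}$ is unbounded. Cauchy's formula $\omega(t)\circ\Phi_t=D\Phi_t\,\omega_0$ holds. It applies to planar flows when they are regarded as three-dimensional flows independent of $x_3$.

**Lemma 2.** *Let $T<T_*(u_0)$. Suppose $u_0^k$ is bounded in $\mathcal X$ and tends to $u_0$ in $L^2$. For large $k$, the solutions $u^k$ exist on $[0,T]$ and satisfy*
$$\|u^k(t)-u(t)\|_{L^2}\le C_T\|u_0^k-u_0\|_{L^2}.$$
*They converge to $u$ in $C([0,T];C^1)$. The flows and their inverses converge uniformly.*

*Proof.* The difference $v=u^k-u$ solves $\partial_tv+u^k\cdot\nabla v+v\cdot\nabla u+\nabla P'=0$, which gives the $L^2$ bound. As long as $t\le T$ and $\|Dv\|_{L^\infty}\le1$, (2.2) bounds $\|v\|_{\mathcal X}$ uniformly in $k$. Interpolation then gives $\|v\|_{C^1}\to0$. A continuity argument concludes. ∎

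## 3. Uniform bounds force bounded deformation

For an open ball $O\Subset\Omega$ and $M\ge1$, put
$$\mathcal E=\mathcal E(O,M)=\{u_0\in\mathcal X:\ T_*=\infty,\ [\omega(t)]_{\Phi_t(O)}\le M\text{ for all }t\ge0\}.$$

**Proposition 3.** *Suppose $\mathcal E$ is dense in a ball $B_{\mathcal X}(u_*,2\varepsilon_0)$. There is $K_0\geq1$ such that*
$$|D\Phi_t(x)|+|D\Phi_t(x)^{-1}|\le K_0$$
*for all $u_0\in\mathcal E\cap B_{\mathcal X}(u_*,\varepsilon_0)$, $x\in O$ and $t\ge0$.*

*Proof.* Fix such $u_0$ and $x$, and a finite time interval. Put $\mathsf A(t)=Du(t,\Phi_t(x))$.

Let $\phi\in C_c^\infty(\mathbb R^d)$ be divergence-free with $[D\phi]_{\mathbb R^d}\le\varepsilon_0/2$. Put $\phi_\rho=\rho^{1+\alpha}\phi((\cdot-x)/\rho)$. This scaling preserves $[D\phi]$, so $\|\phi_\rho\|_{\mathcal X}<\varepsilon_0$ for small $\rho$. Choose $u_0^\rho\in\mathcal E$ within $\rho^{10}$ of $u_0+\phi_\rho$, and set
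$$V^\rho(t,y)=\rho^{-1-\alpha}(u^\rho-u)(t,\Phi_t(x)+\rho y).$$
By Lemma 2, $V^\rho$ is bounded in $L^\infty_tL^2_y$ on balls exhausting $\mathbb R^d$. It is divergence-free and solves
$$\partial_tV^\rho+\frac{u(t,\Phi_t(x)+\rho y)-u(t,\Phi_t(x))}{\rho}\cdot\nabla V^\rho+(Du)V^\rho+\rho^\alpha\operatorname{div}(V^\rho\otimes V^\rho)+\nabla P^\rho=0 .$$
Its pairings with divergence-free test fields are therefore equicontinuous in time. A subsequence converges weakly to a solution $V\in L^\infty_tL^2(\mathbb R^d)$ of
$$\partial_tV+\mathsf Ay\cdot\nabla V+\mathsf AV+\nabla P=0,\qquad\operatorname{div}V=0,\qquad V(0)=\phi,\tag{3.1}$$
and the curls converge in distributions at each time.

The Fourier transform shows that this solution is unique and has the form $\widehat V(t,\xi(t))=B(t)$, where
$$\dot\xi=-\mathsf A^T\xi,\qquad \dot B=-\mathsf AB+2\frac{\xi\cdot\mathsf AB}{|\xi|^2}\,\xi,\qquad B\perp\xi .\tag{3.2}$$
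These are the short-wave equations of [5, 9, 14]. Note that $\xi(t)=D\Phi_t(x)^{-T}\xi(0)$.

By Lemma 2, for each $L$ and small $\rho$, the ball of radius $L\rho$ about $\Phi_t(x)$ lies in $\Phi_t(O)\cap\Phi^\rho_t(O)$. Scaling and lower semicontinuity give $[\operatorname{curl}V(t)]_{\mathbb R^d}\le2M$. By linearity,
$$[\operatorname{curl}V(t)]_{\mathbb R^d}\le(4M/\varepsilon_0)\,[D\phi]_{\mathbb R^d}.\tag{3.3}$$
Cutting off a vector potential, or stream function, extends (3.3) to divergence-free $\phi$ with $\hat\phi\in C_c^\infty(\mathbb R^d\setminus0)$. At the cost of a factor $2$ we may take $\phi$ complex.

Let $\xi_0\perp B_0$ be unit vectors and let $0\neq\hat\psi\in C_c^\infty$. Take
$$\hat\phi(\xi)=h^{-d}\hat\psi((\xi-\xi_0)/h)\,\Pi_\xi B_0,$$
where $\Pi_\xi$ projects onto $\xi^\perp$. For fixed $t$, as $h\to0$,
$$V(t,y)=e^{i\xi(t)\cdot y}\,\big(\psi B(t)+O(h)\big)\big(hD\Phi_t(x)^{-1}y\big),$$
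with the error taken in the Schwartz class. Insert this in (3.3), use $\det D\Phi_t=1$, and let $h\to0$. We obtain
$$|\xi(t)|^s|B(t)|\le CM/\varepsilon_0,$$
where $C$ depends only on $d$ and $\alpha$.

Now take solutions $B_1,\dots,B_{d-1}$ of (3.2) that initially form an orthonormal basis of $\xi_0^\perp$. The determinant $\det(B_1,\dots,B_{d-1},\xi)$ is constant (compare [18]). Indeed, in its derivative the multiples of $\xi$ in $\dot B_i$ drop out. We may also replace $\mathsf A^T\xi$ by $\mathsf A\xi$, since only the component along $\xi$ matters. What remains is a multiple of $\operatorname{tr}\mathsf A=0$. Thus
$$1\le|\xi|\prod_i|B_i|\le(CM/\varepsilon_0)^{d-1}|\xi|^{1-(d-1)s}.$$
Since $(d-1)s>1$, this bounds $D\Phi_t(x)^{-1}$. As the determinant is $1$, it also bounds $D\Phi_t(x)$. ∎

## 4. A kinematic obstruction, and the proof of Theorem 1

For a $3\times3$ matrix $A$, let $\operatorname{ax}A=(A_{32}-A_{23},\,A_{13}-A_{31},\,A_{21}-A_{12})$. Thus $\operatorname{ax}Du=\operatorname{curl}u$ and $\operatorname{ax}(U\otimes\xi)=\xi\times U$.

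**Proposition 4.** *Let $Q=(-\ell,\ell)^3$, $K\ge1$ and $\varepsilon>0$. There exist $\eta>0$ and $f\in C_c^\infty(-\ell,\ell)$, with $\|f\|_{\mathcal Y(\mathbb R)}\le\varepsilon$, for which no pair $(X,A)$ has all of the following properties.*

*The map $X$ belongs to $C^1([0,\infty);C^1(\overline Q;\mathbb R^3))$, and $A$ is a trace-free matrix field. With $F=DX$ and $W=\operatorname{ax}A$, for all $t\geq0$,*
$$\partial_tF=AF,\qquad\det F=1,\qquad|\partial_3X-(1-f(a_1))W|\le\eta,\tag{4.1}$$
$$|F|\le K,\qquad\|A(t)\|_{\mathcal Y(Q)}+\|A(t)\|_{C^\alpha(Q)}\le K.\tag{4.2}$$

The proof is in Section 5. In case (S) it uses only $2<p<\infty$ and $0<\alpha<1$.

*Proof of Theorem 1.* We show that every $\mathcal E(O,M)$ is nowhere dense. Suppose instead that it is dense in $B_{\mathcal X}(u_*,2\varepsilon_0)$, and take $K_0$ from Proposition 3.

Choose a smooth $u_1\in B_{\mathcal X}(u_*,\varepsilon_0/2)$ whose vorticity $\omega_1$ is nonzero at some $x_0\in O$. Fix a small $\rho$ with $B(x_0,2K_0\rho)\Subset O$.

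Take a small surface through $x_0$ transverse to $\omega_1$. Give it coordinates $(a_1,a_2)$, centred at $x_0$, in which the flux form of $\omega_1$ is $da_1\wedge da_2$. Let $\Xi(a)$ be the point reached from $(a_1,a_2)$ by following $\omega_1$ for time $a_3$. For small $\ell$, the map $\Xi$ embeds $2Q$ in $B(x_0,\rho/K_0)$, and
$$\partial_3\Xi=\omega_1\circ\Xi,\qquad\det D\Xi=1 .$$
When $d=2$, regard all flows as independent of $x_3$ and use the horizontal plane as the surface.

For $u_0\in\mathcal E\cap B_{\mathcal X}(u_*,\varepsilon_0)$, put $X=\Phi_t\circ\Xi$ and $A=Du\circ X$. Proposition 3 gives
$$X(t,Q)\subset B(\Phi_t(x_0),\rho),\qquad B(\Phi_t(x_0),2\rho)\subset\Phi_t(O).$$
The second inclusion follows by pulling back radial segments. Interior estimates for $-\Delta u=\operatorname{curl}\omega$ bound $Du$ in $\mathcal Y\cap C^\alpha$ on the smaller ball by $C_\rho(M+\|u_0\|_{L^2})$. Hence (4.2) holds with one constant $K$ for all these $u_0$. The first two relations in (4.1) hold too.

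Take $f$ and $\eta$ from Proposition 4, with $\varepsilon$ small. Put $g(a_1)=\int_0^{a_1}f/(1-f)$. Let $\chi_0\in C_c^\infty(2Q)$ equal $1$ on $Q$; when $d=2$, use a cutoff in $(a_1,a_2)$ only. Regarding $a=\Xi^{-1}(x)$ as a function of $x$, let $w$ be the Leray projection of $\chi_0(a)g(a_1)\nabla_xa_2$.

By (2.1), $\|w\|_{\mathcal X}\le C\varepsilon<\varepsilon_0/2$. On $Q$ we have $(\operatorname{curl}w)\circ\Xi=g'\,\partial_3\Xi$, so
$$(1-f)\operatorname{curl}(u_1+w)\circ\Xi=\partial_3\Xi .$$
Choose $u_0\in\mathcal E$ very close to $u_1+w$. By Cauchy's formula,
$$|\partial_3X-(1-f)W|\le K_0\,|\partial_3\Xi-(1-f)\,\omega_0\circ\Xi|\le\eta$$
for all $t\ge0$. This contradicts Proposition 4.

Part (b) now follows from Baire's theorem, with $M\in\mathbb N$ and $O$ in a countable base.

For (a), consider the set of data for which $[\omega(t)]_\Omega>M$ at some $t<T_*$. It is open, by Lemma 2 and lower semicontinuity. It contains the dense set in (b), by (2.1) and the continuation criterion. Intersect over $M$. ∎

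## 5. Proof of Proposition 4

### 5.1. The function $f$ and notation

Let $0<R\le\ell/8$. Take $\theta\in C_c^\infty(-3R,3R)$ with $0\le\theta\le1$ and $\theta=1$ on $[-2R,2R]$. For large $n$, put $\delta=n^{-1/2}$, $\eta=2^{-20n}$, $T=2^{20n}$ and
$$f(a_1)=\kappa\,\theta(a_1)\sum_{k=n+1}^{2n}\sigma_k\cos(2^ka_1),$$
where
$$\begin{aligned}&\text{(H)}:&&\sigma_k=2^{-\alpha k},&&\kappa=c_0\varepsilon,\quad R=\ell/8;\\ &\text{(S)}:&&\sigma_k=\delta\,2^{-k},&&\kappa=c_0\varepsilon R^{-1/p}.\end{aligned}$$

If $c_0$ is small, independently of $R$, then $\|f\|_{\mathcal Y}\le\varepsilon$ for all large $n$. In case (H) this is the usual bound for Weierstrass sums. In case (S), the sum $\delta\sum\sin(2^ka_1)$ has period $2\pi2^{-n}$ and bounded $L^p$ mean, by Zygmund's inequality for lacunary series [12, Ch. V]. The undifferentiated sum tends uniformly to zero.

Suppose that a pair $(X,A)$ satisfying (4.1)–(4.2) exists for every large $n$. All limits below are as $n\to\infty$ with $R$ fixed. Constants $C$ are independent of $n$. Constants $C_*$ are also independent of $R$. In case (S) we will prove $\kappa\le C_*$, which is a contradiction for small $R$.

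Extend $X$, $A$ and $f$ by even reflection to the torus $(\mathbb R/4\ell\mathbb Z)^3$. With $F=DX$, the identities $\partial_tF=AF$ and $\operatorname{tr}A=0$ persist there. So do the bounds (4.2), up to a constant. Write
$$\langle g\rangle=\frac1T\int_0^T\!\!\int g\,da\,dt,\qquad\|g\|_m=\langle|g|^m\rangle^{1/m},\qquad\|g\|_{m,E}=\|1_Eg\|_m .$$
Convergence in measure refers to this normalised measure. Put
$$Q'=[-R,R]\times[-\ell/2,\ell/2]^2,\qquad Q''=\tfrac34Q.$$
In case (H) set $p=4$. In both cases define $q\in(1,2)$ by $1/q=1/2+1/p$.

Fix a real even $\varphi\in C_c^\infty(\{|\xi|<1/8\})$ equal to $1$ for $|\xi|\le1/16$. For $r=2^{-j}$, $n<j\le2n$, put
$$Sg=\varphi(-ir\nabla)g=\int\check\varphi(z)g(a-rz)\,dz,\qquad\bar g=Sg,\qquad\tilde g=g-\bar g .$$
We use the following *locality* property. Changing $g$ outside a fixed neighbourhood of a set, by an amount $O(r^{-C})$, changes $Sg$ and $\nabla Sg$ on that set by $O(r^N)$ for every $N$. The same holds for any multiplier $m(-ir\nabla)$ whose kernel decreases rapidly at infinity.

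Let $\beta:\mathbb R\to[0,1]$ be smooth, equal to $0$ below $1/4$ and to $1$ above $1/2$. For a matrix $Z$, let $\Gamma(Z)$ be the $2\times2$ Gram matrix of $Ze_2,Ze_3$. Define the smooth functions
$$\Theta(Z)=\beta(\det Z)Z^{-1},\qquad\mathcal H(Z)=\beta(\det Z)\Gamma(Z)^{-1}+(1-\beta(\det Z))I .$$
Set
$$\zeta=X-\bar X,\qquad G=\Theta(\bar F),\qquad H=\mathcal H(\bar F),\qquad Y=G\zeta .$$
The field $Y$ is our version of Shnirelman's unknown. We have $|G|\le C_*$ and $C_*^{-1}I\le H\le C_*I$.

Finally, extend $H$ periodically from $0\le t<T$. Let $H^\sharp$ and $H^\flat$ be its time averages over $[t,t+1/(nr)]$ and $[t,t+n/r]$, respectively.

### 5.2. A good scale

Let $E_j(g)=\|m_0(-ir\nabla)g\|_2$, where $m_0(\xi)=\min(|\xi|,|\xi|^{-1})^{1/2}$.

**Lemma 5.** *One can choose $j=j(n)\in(n,2n]$ such that $E_j(F)\le C\delta$ and, in case (S),*
$$E_j(\nabla A)\le C\delta,\qquad E_j(1_{\{|a_1|<2R\}}F)\le C_*R^{1/2}\delta,\qquad\|H^\sharp-H^\flat\|_2\to0 .$$

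*Proof.* Plancherel's theorem gives $\sum_jE_j(g)^2\le C_*\|g\|_2^2$. With suitable constants, each of the three bounds on $E_j$ therefore fails for at most $n/5$ indices.

Let $\mathcal D_j$ be the difference of the two time-averaging operators. At time frequency $\nu$, its symbol is bounded by $C\min(1,\,n2^j|\nu|,\,n/(2^j|\nu|))$. Hence
$$\sum_j\|\mathcal D_jg\|_2^2\le C\log n\,\|g\|_2^2 .$$
Split $(n,2n]$ into $O(\sqrt n)$ consecutive blocks $I$ of length $O(\sqrt n)$. Write $H_j$ for $H$ at scale $2^{-j}$. For $j,j'\in I$ we have $\|H_j-H_{j'}\|_2\le C\|F_I\|_2$, where $F_I$ is the projection of $F$ to the frequencies $2^{\min I-4}\le|\xi|\le2^{\max I}$. These annuli have bounded overlap. Comparing each $H_j$ with the first one in its block gives
$$\sum_j\|\mathcal D_jH_j\|_2^2\le C\sum_I\big(\log n+\sqrt n\,\|F_I\|_2^2\big)\le C\sqrt n\log n .$$
So $\|\mathcal D_jH_j\|_2^2\le C\log n/\sqrt n$ for all but $n/5$ indices. Some index satisfies all four conditions. ∎

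Fix this $j$ and put
$$\sigma=\sigma_j,\qquad b=\frac{\sigma}{r\delta},\qquad\Lambda=(1-r^2\Delta)^{\alpha/4}.$$
Thus $b=1$ in case (S), while $b\to\infty$ in case (H). Define
$$\tau=S(AF)-\bar A\bar F,\qquad U=\partial_t\zeta-\bar A\zeta .$$
The equation $\partial_tF=AF$ gives the exact identities
$$\partial_t\bar F=\bar A\bar F+\tau,\qquad\partial_kU=(\tilde AF-\tau)e_k-(\partial_k\bar A)\zeta .\tag{5.1}$$
Piola's identity gives
$$\det F-\det\bar F=\operatorname{div}\mathcal Z,\qquad\mathcal Z=\int_0^1\operatorname{adj}(\bar F+hD\zeta)\,\zeta\,dh .\tag{5.2}$$

**Lemma 6.** *We have*
$$\|\zeta\|_\infty\le Cr,\qquad\|\Lambda\zeta\|_2\le Cr\delta,\qquad\|r\nabla\bar F\|_2\le C\delta,\tag{5.3}$$
$$\|\Lambda\tilde A\|_2\le C\sigma,\qquad\|\nabla\bar A\|_p\le Cb,\tag{5.4}$$
$$\|\tau\|_q\le C\sigma,\qquad\|\tau\|_p\le Crb,\qquad\|\tau\|_2=o(rb),\tag{5.5}$$
$$\|U\|_q\le Cr\sigma,\qquad\|\det\bar F-1\|_{2,Q''}\le C\delta.\tag{5.6}$$
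*In case (S), moreover,*
$$\|\zeta\|_{2,Q'}\le\big(C_*R^{1/2}+o(1)\big)\,r\delta.\tag{5.7}$$

*Proof.* The first bound holds because $X$ is Lipschitz. Next,
$$\zeta=r\sum_km_k(-ir\nabla)Fe_k,\qquad m_k(\xi)=\frac{(1-\varphi(\xi))\xi_k}{i|\xi|^2}.$$
Both $(1+|\xi|^2)^{\alpha/4}m_k$ and $\xi\varphi$ are bounded by $C_*m_0$. This proves (5.3). By locality, on $Q'$ we may replace $F$ by $1_{\{|a_1|<2R\}}F$ in this formula, which proves (5.7).

In case (H), the Hölder bound on $A$ gives $|\tau|+r|\nabla\bar A|\le Cr^\alpha=C\sigma$. Summing Littlewood–Paley blocks gives $\|\Lambda\tilde A\|_2\le C\sigma$. Since $\sigma=\delta rb$, (5.4) and (5.5) follow.

In case (S), the bound $E_j(\nabla A)\le C\delta$ gives $\|\Lambda\tilde A\|_2+r^2\|\nabla^2\bar A\|_2\le C\sigma$. The bound on $\nabla\bar A$ follows from (4.2). Write
$$\tau=S(\tilde AF)+\int\check\varphi(z)\big(\bar A(a-rz)-\bar A(a)\big)F(a-rz)\,dz .$$
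Both terms are $O(r)$ in $L^p$, and the first is $O(\sigma)$ in $L^2$. By Taylor's formula, up to $O(\sigma)$ in $L^2$ the second equals
$$-r\sum_k\partial_k\bar A(a)\int z_k\check\varphi(z)F(a-rz)\,dz .$$
The last integral is $O(\delta)$ in $L^2$, because $|\nabla\varphi|\le Cm_0$. Hölder's inequality gives $\|\tau\|_q\le C\sigma$. Interpolation between $L^q$ and $L^p$ completes (5.5).

By (5.1), $\|\nabla U\|_q\le C\sigma$. Let $S_0=\varphi(-4ir\nabla)$. Then $\|U-S_0U\|_q\le Cr\sigma$. Since $S_0\zeta=0$,
$$\|S_0U\|_q=\|[S_0,\bar A]\zeta\|_q\le Cr\|\nabla\bar A\|_p\|\zeta\|_2\le Cr\sigma .$$

Finally, apply $S$ to (5.2). On $Q''$, $S\det F=1+O(r^N)$ by locality. Also $\|S\operatorname{div}\mathcal Z\|_2\le C\|\zeta\|_2/r$ and $\|(1-S)\det\bar F\|_2\le C\|r\nabla\bar F\|_2$. Both are $O(\delta)$, which completes (5.6). ∎

### 5.3. The microlocal pairing

Call a sequence $c=c_n(t,a)$ *slow* if
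$$\|c\|_\infty+\|r\nabla c\|_\infty\le C,\qquad\|r\nabla c\|_2\to0 .$$
No regularity in time is required. Products of slow sequences are slow. By (5.3), smooth functions of $\bar F$, such as $G$ and $H$, are slow. So are their time averages.

Write $g\simeq g'$ if, componentwise,
$$\langle c\,e^{-ia_1/r}(g-g')\rangle=o(\sigma)$$
for every slow $c$ supported in $Q'$. Such a relation may be multiplied by any slow sequence.

**Lemma 7.**

*(a) If $\|g\|_{1,Q'}=o(\sigma)$, then $g\simeq0$. In particular, $zg\simeq0$ if $\|g\|_{q,Q'}\le C\sigma$ and $z$ is bounded and tends to zero in measure on $Q'$.*

*(b) If $\|g\|_{q,Q'}\le C\sigma$, then $r\nabla g\simeq ig\,e_1$.*

*(c) If $g=O(r^{-C})$ has spectrum in $\{r|\xi|\le1/2\}$ and $\|g\|_{q,Q''}\le C\sigma$, then $g\simeq0$.*

*(d) Suppose $\|\Lambda g\|_2\le C\sigma$, $\|z\|_\infty\le C$ and $z=\operatorname{div}Z$ with $\|Z\|_2=o(r)$. Then $zg\simeq0$.*

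*Proof.* Part (a) is Hölder's inequality. For (b), integrate by parts and use $\|r\nabla c\|_{q'}\to0$.

For (c), write $g=(r\partial_1-i)g_1$, where $g_1=m(-ir\nabla)g$ and $m\in C_c^\infty$. Locality gives $\|g_1\|_{q,Q'}\le C\sigma$, so (b) applies.

For (d), we have $\|(1-r^2\Delta)^{-1/2}z\|_2\to0$. By interpolation, $\|\Lambda^{-1}z\|_2\to0$. Multiplication by $ce^{-ia_1/r}$ is uniformly bounded for the norms $\|g\|_2$ and $\|g\|_2+\|r\nabla g\|_2$, hence also for $\|\Lambda g\|_2$. Duality concludes. ∎

By (5.6), $\det\bar F\to1$ in measure on $Q'$. By (a), in terms of size $O(\sigma)$ in $L^q(Q')$ we may therefore compute as if $\det\bar F=1$, $G=\bar F^{-1}$ and $H=\Gamma(\bar F)^{-1}$.

### 5.4. The reduced equation

Put
$$y=\sigma^{-1}e^{-ia_1/r}\binom{Y_2}{Y_3},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad\mathbf e=\binom01 .$$
By (5.3), $\|y\|_2\le C/b$ and $\|y\|_\infty\le C\sqrt n$.

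**Lemma 8.** *For every slow $c$ supported in $Q'$,*
$$\Big\langle c\,\Big(r^{-1}\partial_ty-iHJ\big(\partial_3y+\tfrac\kappa2\mathbf e\big)\Big)\Big\rangle\to0 .\tag{5.8}$$
*Moreover,*
$$\|r^{-1}\partial_ty\|_q+\|\partial_3y\|_{q,Q'}\le C,\qquad\|\partial_3H\|_{p,Q'}\le\begin{cases}C&\text{in case (S)},\\ C\delta b&\text{in case (H)}.\end{cases}\tag{5.9}$$

*Proof.* **Step 1: Shnirelman's cancellation.** If $\det L=1$, then $\Theta(LZ)=\Theta(Z)L^{-1}$. Since $\bar A$ is trace-free, this gives $D\Theta(\bar F)[\bar A\bar F]=-G\bar A$. By (5.1),
$$\partial_tY=GU+D\Theta(\bar F)[\tau]\,\zeta .$$
By (5.3) and (5.5), the last term is $O(r\sigma)$ in $L^q$ and $o(r\sigma)$ in $L^1$. This proves the bound on $\partial_ty$ and the relation
$$r^{-1}\partial_tY\simeq V:=r^{-1}GU.\tag{5.10}$$

**Step 2: divergence and curl.** We simplify the formula for $\partial_kU$ in (5.1). Lemma 7(b) gives $DU\simeq ir^{-1}U\otimes e_1$. Lemma 7(c) gives $\tau\simeq0$. Since $F-\bar F=D\zeta$, Lemma 7(d) gives $\tilde AF\simeq\tilde A\bar F$.

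Differentiate $\partial_t\partial_m\bar X=\bar A\,\partial_m\bar X+\tau e_m$ in $a_k$ and antisymmetrise:
$$(\partial_k\bar A)\bar Fe_m-(\partial_m\bar A)\bar Fe_k=\partial_m\tau\,e_k-\partial_k\tau\,e_m .$$
The right side is $o(b)$ in $L^2$, by (5.5) and Bernstein's inequality. Multiply by $Y_m$, which is $O(r\delta)$ in $L^2$, and sum over $m$. This gives $(\partial_k\bar A)\zeta\simeq(Y\cdot\nabla\bar A)\bar Fe_k$.

Collect the terms and multiply on the right by $G$. With $\xi=G^Te_1$, we obtain
$$ir^{-1}U\otimes\xi\simeq\tilde A-Y\cdot\nabla\bar A .$$
Taking the trace and applying $\operatorname{ax}$ yields
$$V_1\simeq0,\qquad ir^{-1}\xi\times U\simeq\tilde W-Y\cdot\nabla\bar W.\tag{5.11}$$

**Step 3: the source.** We have $\|f\|_\infty\to0$ and $|f(a_1+rz)-f(a_1)|\le Cn\sigma(1+|z|)$. Splitting the sum defining $f$ at $k=j$ gives
$$\|\tilde f\|_\infty+r^2\|\bar f''\|_\infty\le C\sigma.\tag{5.12}$$
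Also $\|\bar f'\|_p\le C$ in case (S), and $\|\bar f'\|_\infty\le C\sigma/r=C\delta b$ in case (H).

On $Q'$, locality gives
$$\tilde f=\kappa\sum_k\sigma_k\big(1-\varphi(2^kre_1)\big)\cos(2^ka_1)+O(r^N).$$
Only indices $k\ge j-3$ contribute, and their amplitudes sum to $O(\sigma)$. Every frequency here other than $1/r$ is at distance at least $1/(2r)$ from $1/r$. One integration by parts therefore shows that
$$\tilde f\simeq\tfrac12\kappa\sigma e^{ia_1/r}.\tag{5.13}$$

**Step 4: incompressibility.** On $Q$, (5.2) gives $rb\operatorname{div}\mathcal Z=rb(1-\det\bar F)$. The right side has spectrum in $\{r|\xi|\le3/8\}$, so it is $\simeq0$ by (5.6) and Lemma 7(c). Lemma 7(b) then gives $b\mathcal Z_1\simeq0$.

The entries of $\operatorname{adj}(\bar F+hD\zeta)-\operatorname{adj}\bar F$ are linear combinations of expressions
$$\partial_k(\zeta_l\,\partial_mg)-\partial_m(\zeta_l\,\partial_kg),$$
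where $g$ is a component of $\bar X$ or of $\zeta$. Hence Lemma 7(d) gives $b\mathcal Z\simeq b(\operatorname{adj}\bar F)\zeta\simeq bY$. Thus $bY_1\simeq0$.

The function $\bar f'/b$ is bounded in $L^p$. Its truncation at a fixed height $L$ is slow, by (5.12), and the remainder is $O(L^{1-p/2})$ in $L^2$. Since $\|bY\|_2\le C\sigma$, letting first $n\to\infty$ and then $L\to\infty$ gives
$$\bar f'\,Y_1\simeq0.\tag{5.14}$$

**Step 5: Cauchy's formula.** Put $\tau_1=S(fW)-\bar f\,\bar W$, that is,
$$\tau_1(a)=\int\check\varphi(z)\big(f(a-rz)-\bar f(a)\big)\big(W(a-rz)-\bar W(a)\big)\,dz .$$
Since $W$ is bounded in $C^\alpha$, Step 3 and Bernstein's inequality give
$$\|\tau_1\|_\infty+\|r\nabla\tau_1\|_\infty\le Cn\sigma r^\alpha=o(\sigma).$$
Apply $S$ and $\nabla S$ to the last relation in (4.1), and use $\eta\le r^{10}$. Uniformly on $Q'$,
$$\begin{aligned}\partial_3\bar X&=(1-\bar f)\bar W+o(\sigma),\\ \partial_3\zeta&=(1-\bar f)\tilde W-\tilde fW+o(\sigma),\\ \partial_3\bar F&=(1-\bar f)D\bar W-\bar f'\,\bar W\otimes e_1+o(\sigma/r).\end{aligned}$$
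The last two formulas, together with $\partial_3Y=G\partial_3\zeta+D\Theta(\bar F)[\partial_3\bar F]\zeta$, prove the remaining bounds in (5.9). The first formula shows that $W$ and $\bar W$ both equal $\bar Fe_3+o(1)$ uniformly on $Q'$.

Where $\det\bar F>1/2$, we have $\bar F\partial_3Y=\partial_3\zeta-(\partial_3\bar F)Y$. Using $|Y|\le Cr$ and Lemma 7(a), we deduce
$$\tilde W-Y\cdot\nabla\bar W\simeq\bar F\big(\partial_3Y+(\tilde f-\bar f'Y_1)e_3\big).\tag{5.15}$$

**Step 6: conclusion.** Where $\det\bar F>1/2$,
$$r^{-1}G(\xi\times U)=(\det G)\;e_1\times(\bar F^T\bar FV).$$
Combining (5.11) with (5.13)–(5.15) therefore gives
$$i\,e_1\times(\bar F^T\bar FV)\simeq\partial_3Y+\tfrac12\kappa\sigma e^{ia_1/r}e_3 .$$
Since $V_1\simeq0$, the last two components of the left side are $\simeq iJ\,\Gamma(\bar F)(V_2,V_3)^T$. Multiply by $iHJ$ and use $(iJ)^2=I$. With (5.10), this is (5.8). ∎

Fix $\chi(a)=\chi_1(a_1/R)\chi_2(a_2,a_3)$, where $\chi_1\in C_c^\infty(-1,1)$ and $\chi_2\in C_c^\infty((-\ell/2,\ell/2)^2)$ are nonnegative and nonzero.

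### 5.5. End of the proof in case (H)

Take $c=\chi$ in (5.8). Integrating in time gives
$$|\langle\chi r^{-1}\partial_ty\rangle|\le C\sqrt n/(rT)\to0 .$$
Integrating by parts in $a_3$ and using (5.9) gives
$$|\langle\chi HJ\partial_3y\rangle|\le\|\partial_3(\chi H)\|_2\,\|y\|_2\le C(1+\delta b)/b\to0 .$$
It follows that $\kappa\langle\chi H\rangle J\mathbf e\to0$. This is impossible, because $H\ge C_*^{-1}I$.

### 5.6. End of the proof in case (S)

Now $b=1$, and the term containing $\partial_3y$ need not be small. Put $v=J(\partial_3y+\frac\kappa2\mathbf e)$, which is bounded in $L^q(Q')$.

We test (5.8) with the slow matrix $c=\chi(H^\flat)^{-1}$. Since $|\partial_tc|\le Cr/n$ and $\|y\|_2\le C$, integration by parts in time gives $\langle c\,r^{-1}\partial_ty\rangle\to0$. Hence
$$\langle cHv\rangle=\langle\chi v\rangle+\langle c(H^\sharp-H^\flat)v\rangle+\langle Nv\rangle\to0,\qquad N:=c(H-H^\sharp).\tag{5.16}$$
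The bounded sequence $H^\sharp-H^\flat$ tends to zero in $L^2$, hence in $L^{q'}$. So the middle term tends to zero.

We show that $\langle Nv\rangle\to0$ by a div–curl argument, in the manner of Murat and Tartar, in the variables $(t,a_3)$. With $L=1/(nr)$,
$$H-H^\sharp=\partial_tZ,\qquad Z(t)=-\int_0^L(1-h/L)H(t+h)\,dh,\qquad|Z|\le\frac C{nr}.$$
Therefore $N=\partial_t(cZ)+O(n^{-2})$ uniformly.

Let the subscript $\mu$ denote mollification in $a_3$ with a compactly supported kernel of width $\mu$. Take $\mu$ small enough that supports stay inside $Q'$. The sequence $N$ is bounded, and $\|\partial_3N\|_p\le C$ by (5.9). Hence $\|N-N_\mu\|_{q'}\to0$ as $\mu\to0$, uniformly in $n$. It suffices to prove $\langle\partial_t(cZ)_\mu\,v\rangle\to0$ for fixed $\mu$.

The constant part of $v$ contributes zero, because $cZ$ is $T$-periodic. For the other part, integrate by parts in $a_3$ and then in $t$:
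$$\langle\partial_t(cZ)_\mu\,J\partial_3y\rangle=\langle\partial_3(cZ)_\mu\,J\partial_ty\rangle+O\Big(\frac{\sqrt n}{\mu nrT}\Big).$$
By (5.9), the first term on the right is at most
$$\frac C{\mu nr}\|\partial_ty\|_1\le\frac C{\mu n}.$$
This proves $\langle Nv\rangle\to0$.

Now (5.16) gives $\langle\chi v\rangle\to0$, that is,
$$\frac\kappa2\Big(\int\chi\,da\Big)\mathbf e-\langle(\partial_3\chi)\,y\rangle\to0 .$$
We have $\int\chi\ge R/C_*$ and $\|\partial_3\chi\|_2\le C_*R^{1/2}$. By (5.7), $\|y\|_{2,Q'}\le C_*R^{1/2}+o(1)$. Consequently $\kappa\le C_*$.

Since $\kappa=c_0\varepsilon R^{-1/p}$ and $C_*$ does not depend on $R$, this is false when $R$ is small. Proposition 4, and with it Theorem 1, is proved. ∎

**Remark.** The restriction $p<\infty$ in Proposition 4 is sharp. Let $f$ be small in $W^{1,\infty}$, and let $\mathcal R_t$ be the rotation through angle $t$ about $e_3$. Then
$$X(t,a)=\mathcal R_{t/2}\Big(\int_0^{a_1}\frac{dh}{1-f(h)},\ a_2,\ (1-f(a_1))a_3\Big)$$
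satisfies (4.1)–(4.2) with $\eta=0$ and a fixed $K$. Genericity in three dimensions in topologies stronger than $C^2$ will thus need a further idea.
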